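\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Shamir's Problem for matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Order the elements of a matroid of rank $rn$ at random and cut the list into $r$-sets, called edges. Let $T$ be the number of edges needed to span, and $T^*$ the number needed before some $n$ of them form a basis. For a partition matroid, determining $T^*$ is Shamir's Problem, and Kahn showed that $T^*=T$ with high probability. We prove a law that holds across matroids.

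\medskip\noindent
\textbf{Theorem.} \emph{For every uniformly dense matroid, with high probability, $T^*\sim T$ if $T\gg n$, and $T^*=T$ if $T>(1/2+\eps)n\log n$.}

\medskip\noindent
The same holds for common bases of $r$ independently ordered matroids. The main tool is a comparison theorem, valid for all matroids, which says that partition matroids are the worst case. The argument does not use Kahn's theorem, and gives a new proof of it.
\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

Shamir's Problem \cite{Erdos} asks how many random $r$-subsets of a set are needed before some of them partition it. Johansson, Kahn and Vu \cite{JKV} found the order of magnitude. Kahn then found the asymptotics \cite{AsSh} and the hitting time \cite{Hit}: w.h.p.\footnote{With probability tending to $1$ as $n\to\infty$.} a perfect matching is present once every vertex is covered. There are now corresponding theorems for clique factors \cite{HKMP} and loose Hamilton cycles \cite{LL}.

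These results say that, for some very symmetric structures, a sample that covers also covers exactly. The natural general home for ``covering'' and ``covering exactly'' is a matroid, where they mean spanning and being a basis. We show that the phenomenon persists there, with no assumption of symmetry or representability.

Fix positive integers $r_1,\dots,r_g$ with sum $r\ge2$. For each \emph{type} $a\in[g]$ let $M_a$ be a matroid of rank $r_an$ on a set $E_a$ of size $r_aN$, and let $M$ be the direct sum of the $M_a$'s. Take an $N\times r$ array with $r_a$ columns of type $a$. Fill these columns with $E_a$ uniformly at random, independently for different $a$. The rows $A_1,\dots,A_N$ are the \emph{edges}, and a \emph{perfect matching} (p.m.) is a set of $n$ edges whose union is a basis of $M$. For $g=r$ this is a random instance of the intersection problem for $r$ matroids, and for $g=1$ of the matroid $r$-parity problem. Set
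\begin{align*}
T&=\min\{t: A_1\cup\dots\cup A_t\text{ spans }M\},\\
T^*&=\min\{t:\{A_1,\dots,A_t\}\text{ contains a p.m.}\},
\end{align*}
with $\min\emptyset=\infty$. Of course $T^*\ge T$.

Write $\cork S=\rk E-\rk S$. Say a matroid on $E$ is \emph{$C$-balanced} if for all $S\subseteq E$,
\begin{equation}\label{bal}
\frac{|S|}{|E|}\le C\,\frac{\rk S}{\rk E}
\qquad\text{and}\qquad
\frac{|E\sm S|}{|E|}\ge \frac1C\,\frac{\cork S}{\rk E}.
\end{equation}
The $1$-balanced matroids are those usually called \emph{uniformly dense}. They include every disjoint union of bases, every matroid of positive rank with a transitive automorphism group, and all truncations of these. The cycle matroid of a graph with maximum degree $\Delta$ and edge-connectivity at least $c\Delta$ is $(2/c)$-balanced.

In the next three theorems $C$ and $\eps>0$ are fixed, $\omega=\omega(n)$ tends to infinity arbitrarily slowly, and $N\gg n$. The first gives the asymptotics and the second the hitting time.

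\begin{thm}\label{ThmA}
If the $M_a$'s are $C$-balanced, then w.h.p.\ $T^*\le\max\{(1+\eps)T,\ \omega n\}$.
\end{thm}

\begin{thm}\label{ThmB}
If the $M_a$'s are uniformly dense, then w.h.p.
\[
T^*\le\max\{T,\ (1/2+\eps)n\log n\}.
\]
\end{thm}

Both follow from a single statement. Let $T_\eps$ be the least $t$ for which $A_1\cup\dots\cup A_t$ has corank at most $n^{1/2-\eps}$ in $M$.

\begin{thm}\label{ThmC}
If the $M_a$'s are $C$-balanced, then w.h.p.
\[
T^*\le\max\{T,\ (1+\eps)T_\eps,\ \omega n\}.
\]
\end{thm}

Kahn's hitting time theorem is the case of Theorem~\ref{ThmB} in which $g=1$ and $M$ consists of $rn$ independent parallel classes of equal, very large size. The relevant edges are then, up to $o(1)$ in total variation, independent uniform $r$-tuples of classes, and $T\sim n\log n$. Discarding degenerate and repeated tuples gives the usual hypergraph process, and does not affect p.m.s.

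For two matroids, Edmonds' intersection theorem is available. It was used by Frieze and McKay \cite{FM} for rainbow spanning trees. The work closest to ours is that of Frieze and Pegden \cite{FP}, who raise the question of common bases for general matroids and study $r$ copies of the cycle matroid of $K_{n+1}$. They prove $T^*=T$ w.h.p.\ for $r=2$, and $T^*=O(n\log n)$ for $r\ge3$. In that example $T\sim\frac12n\log n$ and $T_{0.05}\le0.3\,n\log n$ w.h.p., so Theorem~\ref{ThmC} gives $T^*=T$ for every $r$. The general threshold theorem of \cite{FKNP} does not see constants, and its logarithmic factor prevents it from giving bounds below order $n\log n$. Theorem~\ref{ThmA} applies wherever $T$ lies between $n$ and $n\log n$.

\medskip
Our proof does not follow the counting approach of \cite{JKV,AsSh,Hit}. It first removes the matroid. Let $V_a$ be a set of $r_an$ \emph{vertices}, and take $r_am$ \emph{stubs} of type $a$. Attach $d_v$ of these to each $v\in V_a$, and call any remaining ones \emph{dead}. Placing the stubs at random in an $m\times r$ array, as above, gives the \emph{configuration hypergraph} $\h(d)$. A p.m.\ of $\h(d)$ is a set of $n$ edges covering all vertices. This is the special case of our model in which each $M_a$ is a partition matroid, with the dead stubs as loops.

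Given disjoint independent sets $I_1,\dots,I_K$ of $M_a$, define their \emph{degree sequence} by
\begin{equation}\label{conj}
d_v=|\{i:|I_i|\ge v\}|\qquad(v\in V_a=[r_an]).
\end{equation}

\begin{thm}\label{ThmD}
Let the $M_a$'s be arbitrary, with $|E_a|=r_am$. In each choose $K$ disjoint (possibly empty) independent sets, and let $d$ be the resulting degree sequence. Then for $1\le s\le m/4$,
\[
\pr(T^*>m)\le\pr\big(\text{the first $m-2s$ edges of $\h(d)$ contain no p.m.}\big)+O\Big(\frac{Km^2\log(Km)}{s^3}\Big).
\]
\end{thm}

The degree sequences that arise may be irregular, with average far below $\log n$. They are handled by the next result. For regular hypergraphs of fixed degree, the existence of p.m.s was settled by Cooper, Frieze, Molloy and Reed \cite{CFMR}.

\begin{thm}\label{ThmE}
Fix $\gamma>0$ and let $m=kn$ with $1\ll k=n^{o(1)}$. Suppose there are at most $n^{0.9}$ dead stubs,
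\begin{equation}\label{degs}
\gamma k\le d_v\le n^{o(1)}\ \text{ for all }v,\qquad\text{and}\qquad\sum d_v^2=O(k^2n).
\end{equation}
Then w.h.p.\ the first $m-2n^{0.8}$ edges of $\h(d)$ contain a p.m.
\end{thm}

\medskip\noindent
\emph{Limitations.} We only sketch the following examples, on which nothing below depends. In all of them $g=1$.

Neither half of \eqref{bal} can be omitted. Making half the elements loops in Shamir's Problem doubles $T$ but multiplies $T^*$ by about $2^r$. And if a uniform direct summand has two thirds of the rank but a fraction $\beta=o(1)$ of the elements, then $T$ can be of order $n/\beta$, while $T^*=\Omega(n/\beta^2)$.

The exponent $1/2$ reflects the birthday problem. Take $rn+n^{1-c}$ large parallel classes, with $0<c<1/2$, and truncate to rank $rn$. Then $T\sim cn\log n$. At time $T$ about $n^{1-c}$ classes (ignoring logarithms) have been seen just once, and about $n^{1-2c}$ pairs of the corresponding edges intersect. Each such pair leaves a class uncovered, whereas a p.m.\ could miss at most $r-1$ of the classes seen.

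We do not recover the count of p.m.s in \cite{Hit}. It would also be interesting to know whether $T^*\le T+O(n)$ w.h.p.\ for all $C$-balanced matroids with $N\gg n$.

\medskip\noindent
\textbf{Usage}

Asymptotics refer to $n\to\infty$, and $x\ll y$ means $x=o(y)$. Implied constants may depend on all fixed parameters, except in Sections~\ref{Frac} and~\ref{Second}, where they depend only on $r$. We write $x\pm y$ for a quantity within $y$ of $x$, and omit inessential roundings.

The \emph{mates} of an element or stub are the other entries of its row. An edge is \emph{degenerate} if two of its stubs are at the same vertex. Incidences between edges and vertices are counted with multiplicity. We set $V=\bigcup V_a$ and $\vol(S)=\sum_{v\in S}d_v$ for $S\subseteq V$. Standard matroid facts may be found in \cite{Schrijver}.

\section{Skeleton}\label{Skeleton}

In this section we reduce everything to Theorem~\ref{ThmD} and three lemmas. Note first that $s=n^{0.8}$ makes the error in Theorem~\ref{ThmD} tend to zero when $K=n^{o(1)}$ and $m=n^{1+o(1)}$. So Theorems~\ref{ThmD} and~\ref{ThmE} together say:
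\begin{equation}\label{both}
\parbox{0.84\textwidth}{\emph{if $|E_a|=r_akn$ with $1\ll k=n^{o(1)}$, and the $M_a$'s have disjoint independent sets that miss at most $n^{0.9}$ elements and satisfy \eqref{degs}, then w.h.p.\ there is a p.m.}}
\end{equation}

From now until the end of the proof of Theorem~\ref{ThmC} the $M_a$'s are $C$-balanced, so in particular loopless. For $W\subseteq E_a$, the matroid union theorem says that the largest size of a union of $i$ independent subsets of $W$ is
\begin{equation}\label{rho}
\rho_i(W)=\min_{S\subseteq W}\big(i\rk S+|W\sm S|\big).
\end{equation}
By a theorem of Dias da Silva \cite{DdS}, $W$ has a \emph{rank partition}. This is a partition into independent sets $I_1,I_2,\dots$, of nonincreasing sizes, with $|I_1|+\dots+|I_i|=\rho_i(W)$ for every $i$.

Suppose the elements of $E_a$ seen so far have corank $c$. By \eqref{bal}, at least $c\lambda$ unseen elements would increase the rank, where $\lambda=N/(Cn)$. So when $u$ elements remain unseen, the next one multiplies the expected corank by at most $1-\lambda/u\le(1-1/u)^\lambda$. The product telescopes, giving
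\begin{equation}\label{decay}
\E\cork(A_1\cup\dots\cup A_t)\le rn(1-t/N)^{N/(Cn)}\le rne^{-t/(Cn)}.
\end{equation}
Thus Theorem~\ref{ThmC}, applied with $\eps/10$ in place of $\eps$, implies Theorem~\ref{ThmB}. It implies Theorem~\ref{ThmA} because $T_\eps\le T$.

The only other information we need on the spanning process is the following.

\begin{lemma}\label{LSample}
Fix $\eps\in(0,1/4]$ and $\zeta>0$. Suppose $n\ll m=O(n\log n)$, $\pr(T_\eps\le m)\ge\zeta$ and $m':=(1+\eps)m\le N$. Let $k=m'/n$, and let $W_a$ be the set of elements of type $a$ in the first $m'$ edges. There is a fixed $\gamma>0$ such that, with $j=\gamma k$, w.h.p.\ a rank partition of $W_a$ and its degree sequence satisfy
\begin{itemize}
\item[(a)] $|I_j|\ge r_an-2jn^{1/2-\eps}$;
\item[(b)] $\max d_v=O(\log n)$ and $\sum d_v^2=O(k^2n)$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
We may assume $\eps\le1/4$ and $\omega\le\log n$. Fix $\zeta\in(0,1)$, and let $m$ be the least integer with $m\ge\omega n/2$ and $\pr(T_\eps\le m)\ge\zeta$. Then $m=O(n\log n)$ by \eqref{decay}, and $m\le\max\{T_\eps,\omega n/2\}$ with probability at least $1-\zeta$. As $\zeta$ is arbitrary, it is enough to show that w.h.p.\ $T^*\le\max\{T,m'\}$, where $m'=(1+\eps)m$.

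If $m'>N$, take rank partitions of the $E_a$'s. By \eqref{bal} and \eqref{rho}, all their degrees lie between $\lfloor N/(Cn)\rfloor$ and $\lceil CN/n\rceil$, so \eqref{both} applies.

Suppose then that $m'\le N$. Condition on sets $W_a$ as in Lemma~\ref{LSample}, with union $W$, and note that the arrangement of $W$ in the first $m'$ rows is uniform. As in Kahn's reduction \cite{AsSh}, we deal with the scarce part of the sample by hand. For each type and each $i\le j$, extend $I_i$ to a basis of $W_a$ using elements of $I_1$. Let $P$ be the set of all elements used. Then $P$ is independent, and by (a) both $|P|$ and $\cork W$ are at most some $h=n^{1/2-\eps+o(1)}$.

Let $U$ be the union of the edges that meet $P$ and the edges after $A_{m'}$ that increase the rank. It consists of $u\le2h$ edges, all present by time $\max\{T,m'\}$. Also $I_i\cup U$ spans $M_a$ for every $i\le j$.

We claim that w.h.p.\ $U$ is independent. First expose, one at a time, the mates of the elements of $P$. By (b), $W$ is a union of $O(\log n)$ independent sets, so a set of rank $O(h)$ spans $O(h\log n)$ elements of $W$. The probability that some mate is spanned by $P$ and the earlier mates is therefore $O(h^2\log n/n)=o(1)$.

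Next expose the later edges in order. By \eqref{decay} and $N\gg n$, w.h.p.\ $T\le(1-n^{-\eps})N$. Until that time a new entry lies in a given flat of rank $O(h)$ with probability $O(hn^{\eps-1})$, by \eqref{bal}. Condition on one entry of the next edge being outside the span of all earlier edges, and expose the other entries after it. The probability that this edge destroys the independence of $U$ is then $O(hn^{\eps-1})$. At most $h$ later edges join $U$, so the total probability of failure is $O(h^2n^{\eps-1})+o(1)=o(1)$. This proves the claim.

Now contract $U$. The matroid induced on $W_a\sm U$ has rank $r_a(n-u)$, and the elements of $W\sm U$ are still uniformly arranged in their rows. For $i\le j$ choose a basis of the new matroid in $I_i\sm U$. For $i>j$ choose an independent subset of $I_i\sm U$ of size $(|I_i|-r_au)^+$. These sets miss only $O(h\log n)$ elements, and their degrees are $\max\{j,d_{v+r_au}\}$. So by (b) we may apply \eqref{both}. The resulting p.m., together with the edges of $U$, is a p.m.\ for $M$.
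\end{proof}

Theorem~\ref{ThmE} rests on two lemmas. Call a degree sequence \emph{$(\kappa,\delta)$-regular} if it has no dead stubs and all its degrees are $(1\pm\delta)\kappa$.

\begin{lemma}\label{LClean}
Fix an integer $Q$ and $\delta\in(0,1/4)$. Under the hypotheses of Theorem~\ref{ThmE} there are $\kappa=\Theta(k)$ and a procedure exposing part of $\h(d)$ that w.h.p.\ finds, among the first $m-2n^{0.8}$ edges,
\begin{itemize}
\item[(a)] a matching of $o(n)$ edges, and
\item[(b)] disjoint families $\h_1,\dots,\h_Q$ which, given what has been exposed, are independent configuration hypergraphs on the uncovered vertices, with $(\kappa,\delta)$-regular degree sequences.
\end{itemize}
\end{lemma}

\begin{lemma}\label{LTwo}
There are $\delta\in(0,1/4)$ and $c>0$, depending only on $r$, such that the following holds for $1\ll\kappa=n^{o(1)}$. If $\h_1$ is a configuration hypergraph with a $(\kappa,\delta)$-regular degree sequence, then w.h.p.\ $\h_1$ has this property: for every $(\kappa,\delta)$-regular $d$, an independent $\h(d)$ on the same vertices satisfies
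\[
\pr(\h_1\cup\h(d)\text{ contains a p.m.}\mid\h_1)\ge c.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{ThmE}]
Apply Lemma~\ref{LClean} with the $\delta$ of Lemma~\ref{LTwo}. Given $\h_1$, the families $\h_2,\dots,\h_Q$ provide independent chances to complete the matching. So the probability of failure is at most $(1-c)^{Q-1}+o(1)$, and $Q$ is arbitrary.
\end{proof}

\noindent
\emph{Outline.} Section~\ref{Conc} collects concentration statements. Section~\ref{Comp}, which contains the main idea, proves Theorem~\ref{ThmD}. Lemmas~\ref{LSample} and~\ref{LClean} are proved in Sections~\ref{Samples} and~\ref{Cleaning}.

Lemma~\ref{LTwo} occupies Sections~\ref{Frac} and~\ref{Second}. A plain second moment calculation fails there, because edges at vertices of different degrees are used with different frequencies. We use a sparse random matching of $\h_1$ to cancel these differences, after which the second moment is bounded.

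\section{Concentration}\label{Conc}

We use without further comment the Chernoff bounds for binomial and hypergeometric variables and Azuma's inequality \cite{JLR}. We also use its standard consequence that a function of a bounded number of uniform permutations of $O(m)$ points, changed by $O(1)$ by any transposition, deviates from its mean by $\Omega(m)$ with probability $e^{-\Omega(m)}$.

Let $D$ be a function of independent Bernoulli variables whose means sum to at most $\sigma$, and suppose that changing one variable changes $D$ by at most $b$. Freedman's inequality \cite{Freedman}, applied to the Doob martingale, gives
\begin{equation}\label{Free}
\pr(|D-\E D|\ge t)\le2\exp[-t^2/(2b^2\sigma+bt)].
\end{equation}

Set $\varphi(x)=x\log x-x+1$.

\begin{lemma}\label{LPoint}
Let $J$ be a sum of independent Bernoulli variables, each of mean at most $1/2$, with $\E J=\mu$. Then $\pr(J=y)\le\exp[-\mu\varphi(y/\mu)]$. If $y=\Theta(\mu)$, the bound improves by a factor $O(\mu^{-1/2})$.
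\end{lemma}

\begin{proof}
The case $y=0$ is clear. Otherwise tilt the law by $e^{\lambda J}$, with $e^\lambda=y/\mu$. Then
\[
\pr(J=y)=e^{-\lambda y}\,\E e^{\lambda J}\,\tilde\pr(J=y)\le e^{-\mu\varphi(y/\mu)}\,\tilde\pr(J=y).
\]
Under $\tilde\pr$, $J$ is again a sum of independent Bernoulli variables, with variance $v=\Theta(\mu)$ if $\lambda=O(1)$. Its characteristic function has modulus at most $e^{-v(1-\cos\theta)}$, so its point probabilities are $O(v^{-1/2})$.
\end{proof}

The next lemma says that once the corank can be small, it is soon exponentially unlikely to be much larger. The martingale in its proof is of the kind used by Aldous \cite{Aldous}.

\begin{lemma}\label{LTail}
Order the elements of a $C$-balanced matroid of rank $n'$ at random, and let $c_t$ be the corank of the first $t$. If $\pr(c_t\le h_0)\ge\zeta$ and $0<\eta\le1$, then for every integer $\ell\ge1$,
\[
\pr(c_{(1+\eta)t}\ge h_0+\ell)\le\zeta^{-1}\exp[-\eta^2t\ell/(24Cn')].
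\]
\end{lemma}

\begin{proof}
Let $h=\lceil\ell/2\rceil$, $w(c)=\min\{1,(c-h_0-h+1)^+/h\}$ and $Y=\sum_{i\ge0}w(c_i)$. If $c_t\le h_0$ then $Y\le t$. If $c_{(1+\eta)t}\ge h_0+\ell$ then $Y\ge(1+\eta)t$.

Let $u(W)$ be the expectation of $\sum_{i\ge|W|}w(c_i)$, given that $W$ is the set of the first $|W|$ elements. For $x\notin W$ we claim that
\[
0\le u(W)-u(W+x)\le b:=Cn'/h.
\]
Run the two processes using the same ordering, with $x$ skipped in the second. After equally many steps the second set is the first plus one element. So corresponding terms differ by an amount in $[0,1/h]$, and differ only when the first corank is in $[h_0+h,h_0+2h-1]$. By \eqref{bal}, the expected time spent at each of these $h$ values is at most $Cn'/h$. This gives the claim.

For uniform $x\notin W$, the difference $u(W)-u(W+x)$ has mean $w(\cork W)$. Let $W_i$ be the set of the first $i$ elements. Since $e^{-y}\le1-y+y^2$ for $|y|\le1$, the sequence
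\[
\exp\Big[\lambda u(W_i)+(\lambda-\lambda^2b)\sum_{i'<i}w(c_{i'})\Big]
\]
is a supermartingale whenever $|\lambda|b\le1$. Hence $\E e^{(\lambda-\lambda^2b)Y}\le e^{\lambda u(\emptyset)}$.

Let $\theta=\eta/(6b)$. The choice $\lambda=-\theta$ gives $e^{\theta u(\emptyset)}\le\zeta^{-1}e^{(1+\eta/6)\theta t}$. The choice $\lambda=\theta$ then gives
\[
\pr(Y\ge(1+\eta)t)\le\zeta^{-1}\exp\big[\theta t\big(1+\eta/6-(1-\eta/6)(1+\eta)\big)\big]\le\zeta^{-1}e^{-\eta\theta t/2}.\qedhere
\]
\end{proof}

\section{Comparing matroids}\label{Comp}

Here we prove Theorem~\ref{ThmD}. We gradually merge the given independent sets into a nested family, using the random exchanges of swap rounding \cite{CVZ}. The point is that the probability of having no p.m.\ is almost convex along such exchanges.

Convexity in exchange directions is the principle behind pipage rounding \cite{CCPV}. Leaving a few edges unused to make samples nearly independent is familiar from interpolation arguments for the configuration model \cite{Salez}. For the much simpler property of spanning, the extremality of partition matroids goes back to Lomonosov and Polesskii \cite{LP}.

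Regard the $rm$ objects placed in the array as \emph{tokens}. A \emph{labeling} $\ell$ gives each token of type $a$ a label, which is either an element of $E_a$ or a new loop. Labels may be repeated. A p.m.\ for $\ell$ is a set of $n$ rows whose $rn$ labels are distinct and form a basis. Let $\tau_\ell$ be the first time there is one, and set
\[
\Phi(\ell)=\frac1s\sum_{t=m-2s+1}^{m-s}\pr(\tau_\ell>t),\qquad
\pi_\ell(p)=\sum_t\pr(\tau_\ell=t,\ p\in A_t).
\]
Since each row has $r$ tokens,
\begin{equation}\label{pisum}
\sum_p\pi_\ell(p)\le r.
\end{equation}

\begin{lemma}\label{LConvex}
Let $p,q$ be tokens of the same type with different labels $x,y$. Let $\ell_x$ (resp.\ $\ell_y$) be obtained from $\ell$ by giving both tokens the label $x$ (resp.\ $y$). Then
\[
\Phi(\ell)\le\tfrac12\big(\Phi(\ell_x)+\Phi(\ell_y)\big)+m^2s^{-3}\pi_\ell(p).
\]
\end{lemma}

\begin{proof}
Fix $t\le m-s$. For $z,z'\in\{x,y\}$, let $F_{zz'}$ indicate that the first $t$ rows contain no p.m.\ when $p$ has label $z$ and $q$ has label $z'$. By symmetry $\E F_{xy}=\E F_{yx}$, so we want a lower bound on the expectation of
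\[
\Gamma=F_{xx}+F_{yy}-F_{xy}-F_{yx}.
\]
If $p$ or $q$ is outside the first $t$ rows, then $\Gamma=0$. If they are in the same row, then $\Gamma\ge0$, because a row with a repeated label is useless.

Otherwise, condition on the contents $\mathcal R$ of the other $t-2$ of the first $t$ rows. Let $\sigma$ and $\sigma'$ be the sets of mates of $p$ and $q$. Let $f(z,\sigma)$ indicate that there is no p.m.\ in $\mathcal R$ together with one further row, consisting of $\sigma$ and a token labeled $z$. A p.m.\ cannot use a label twice, so
\[
F_{zz}=f(z,\sigma)f(z,\sigma'),\qquad\text{while}\qquad F_{zz'}\le f(z,\sigma)f(z',\sigma').
\]
Hence, with $\Delta(\sigma)=f(x,\sigma)-f(y,\sigma)$,
\begin{equation}\label{square}
\Gamma\ge\Delta(\sigma)\Delta(\sigma').
\end{equation}

If $\sigma$ and $\sigma'$ were independent, the right side would have nonnegative mean. To approximate this, set $u=m-t+2>s+1$. The tokens outside $\mathcal R\cup\{p,q\}$ suffice to draw, uniformly at random, $u$ disjoint sets $\sigma_1,\dots,\sigma_u$ with the same numbers of tokens of each type as $\sigma$. Any two of these have the joint law of $(\sigma,\sigma')$. If $\Delta$ takes the value $1$ on $\alpha$ of them and $-1$ on $\beta$ of them, then
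\[
\sum_{i\ne i'}\Delta(\sigma_i)\Delta(\sigma_{i'})=(\alpha-\beta)^2-(\alpha-\beta)-2\beta\ge-2\beta.
\]
So the conditional mean of \eqref{square} is at least $-(2/s)\pr(\Delta(\sigma)=-1\mid\mathcal R)$.

If $\Delta(\sigma)=-1$, then $\mathcal R$ contains no p.m., but acquires one when the row of $p$, labeled by $\ell$, is added. By symmetry among the first $t$ rows,
\begin{align*}
\E\Gamma&\ge-\frac2s\,t(t-1)\,\pr(\tau_\ell=t-1,\ p\in A_{t-1},\ q\in A_t)\\
&\ge-\frac{2m^2}{s^2}\,\pr(\tau_\ell=t-1,\ p\in A_{t-1}).
\end{align*}
The second line holds because, given the first $t-1$ rows, $q$ is in $A_t$ with probability at most $1/(m-t+1)$. Now average over $t$ and divide by $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmD}]
Let $\ell_0$ label each token of the chosen sets $I_i$ by itself, and every other token by the loop. Then $\pr(T^*>m)\le\Phi(\ell_0)$. We change labels at random, independently of the array. At all times the tokens of each $I_i$ will have distinct labels forming an independent set $L_i$.

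In each step choose a token $p$ and an index $i'\in[K]$, uniformly and independently. Do nothing unless $p$ lies in some $I_i$ and, for the set $I_{i'}$ of the same type, we have $|I_i|\le|I_{i'}|$ and $x:=\ell(p)\notin L_{i'}$. In that case there is $y\in L_{i'}\sm L_i$ such that both $L_i-x+y$ and $L_{i'}-y+x$ are independent. Indeed, if $L_{i'}+x$ is independent, we augment $L_i-x$ from $L_{i'}$. If not, the circuit in $L_{i'}+x$ contains some $y\neq x$ outside the span of $L_i-x$. Let $q$ be the token of $I_{i'}$ labeled $y$, and pass to $\ell_x$ or $\ell_y$ with probability $1/2$ each.

As $p$ is uniform, Lemma~\ref{LConvex} and \eqref{pisum} show that each step decreases $\E\Phi$ by at most $m/s^3$.

To bound the number of steps, sum over types and ordered pairs $(i,i')$ to form
\[
D=\sum\big(\min\{|L_i|,|L_{i'}|\}-|L_i\cap L_{i'}|\big)\in[0,rmK].
\]
At least $D/2$ of the $rmK$ choices of $(p,i')$ lead to a change. The sum of the terms $|L_i\cap L_{i'}|$ is the sum of the squares of the multiplicities of the labels (other than the loop). A change adds $1$ to the multiplicity of one of $x,y$ and subtracts $1$ from the other, each way with probability $1/2$. So it decreases $D$ by $2$ on average. Thus each step multiplies $\E D$ by at most $1-1/(rmK)$, and after $2rmK\log(rmK)$ steps we have $\pr(D>0)\le1/(rmK)$.

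When $D=0$, the sets $L_i$ of each type are nested. The labels in use then form an independent set, and their multiplicities are given by \eqref{conj}. The labeled array is therefore $\h(d)$, and $\Phi$ is at most the probability on the right side of the theorem.
\end{proof}

\section{Samples}\label{Samples}

We prove Lemma~\ref{LSample}. Fix a type $a$, and write $W=W_a$, $n'=r_an$ and $h_0=n^{1/2-\eps}$. Thus $|W|=kn'$. Coranks refer to $M_a$.

\begin{proof}[Proof of (a)]
Let $W'\subseteq W$ consist of the elements in the first $(1+\eps/2)m$ edges. For $c>2h_0$, Lemma~\ref{LTail} gives
\[
\pr(\cork W'\ge c)\le\zeta^{-1}e^{-\Omega(kc)}.
\]
Given $W$, the set $W\sm W'$ is a uniform subset of $W$ of fixed size at least $\eps|W|/4$. If $\gamma\le\eps/8$, it contains any given set of at most $jc\le\gamma|W|$ elements with probability at least $(\eps/8)^{jc}$. Consequently
\[
\pr(\exists S\subseteq W:\ \cork S=c,\ |W\sm S|\le jc)\le(8/\eps)^{jc}\,\zeta^{-1}e^{-\Omega(kc)}.
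\]
For small enough $\gamma$, the sum of these bounds over $c>2h_0$ is $o(1)$. If there is no such $S$ for any $c>2h_0$, then \eqref{rho} gives $\rho_j(W)\ge jn'-2jh_0$. Since no $I_i$ has more than $n'$ elements, (a) follows.
\end{proof}

\begin{proof}[Proof of (b)]
By \eqref{conj} and \eqref{rho}, we have $\sum_v(d_v-i)^+=|W|-\rho_i(W)=f(\mathbf 1_W)$, where
\[
f(z)=\max_{S\subseteq E_a}\Big(\sum_{x\in S}z_x-i\rk S\Big).
\]
This function is convex. For a probability measure $\nu$ on $E_a$, let $\Psi(\nu)$ be the mean of $f$ at the vector of counts of $|W|$ independent samples from $\nu$. By Hoeffding's comparison of sampling with and without replacement \cite[Theorem~4]{Hoeffding}, whose proof applies equally to vectors, $\E f(\mathbf 1_W)\le\Psi(\nu_0)$ for the uniform measure $\nu_0$.

Let $n''=\lfloor n'/C\rfloor$. By \eqref{bal}, $n''\nu_0$ lies in the base polytope of the truncation of $M_a$ to rank $n''$. The second derivative of $\Psi$ in a direction $e_x-e_y$ is a nonnegative combination of the quantities
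\[
f(z+2e_x)+f(z+2e_y)-2f(z+e_x+e_y)\ge0.
\]
Every edge of a base polytope is parallel to some $e_x-e_y$. So from the relative interior of any face of positive dimension we can move to a smaller face without decreasing $\Psi$. Thus $\Psi$ is maximized at a vertex, that is, at the uniform measure on an independent set of size $n''$.

With $X$ binomial with parameters $|W|$ and $1/n''$, we have $\E X\le2Ck$. So for $i\ge k_1:=\lceil20Ck\rceil$,
\[
\E\sum_v(d_v-i)^+\le n''\,\E(X-i)^+\le n'\,\E e^{2(X-i)}\le n'e^{-i}.
\]
Taking $i=k_1+2\log n$ bounds the maximum degree w.h.p. Summing over $i\ge k_1$ gives $\E\sum_v((d_v-k_1)^+)^2=o(n)$, so w.h.p.\ $\sum d_v^2=O(k^2n)$.
\end{proof}

\section{Cleaning}\label{Cleaning}

We prove Lemma~\ref{LClean}. We set aside $Q$ nearly regular families of edges, and then greedily cover the vertices at which they are not regular enough. As in the algorithm of Karp and Sipser \cite{KS}, vertices that are running out of edges take priority.

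\medskip\noindent
\emph{Colors.} Let $\phi=\gamma/2\le1/2$, and \emph{mark} $\phi k$ stubs at each vertex. Call the last $2n^{0.8}$ rows \emph{deleted}. Give each undeleted row whose stubs are all marked an independent uniform \emph{color} from $[Q]$, and call the remaining undeleted rows \emph{spare}. The \emph{kind} of a cell records its type, whether its stub is marked, and whether its row is deleted, spare or of a particular color.

Expose the kinds of all cells, and for each stub the kind of its cell. The stubs of each kind are then uniformly arranged in the cells of that kind, independently for different kinds. W.h.p.\ each color has $(1+o(1))\phi^rm/Q$ rows, and so each kind occurring in undeleted rows has $\Omega(m)$ cells. Also, w.h.p.\ no vertex has more than $10$ stubs in deleted rows, since the probability of this failing is at most $rn\cdot n^{-2.2+o(1)}$. Discard the stubs in deleted rows.

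Set $\kappa=\phi^rk/Q$. Given the kinds of the cells, the number of stubs of a given color at a given vertex is hypergeometric with mean $(1+o(1))\kappa$.

\medskip\noindent
\emph{The procedure.} We expose one edge per step, and remove its stubs from consideration. An uncovered vertex is \emph{irregular} if, for some color, its number of remaining stubs of that color is not $(1\pm\delta)\kappa$. It is \emph{urgent} if it has at most $\kappa/2$ remaining stubs in all. Initially no vertex is urgent.

In each step, select a remaining stub by the first applicable rule:
\begin{itemize}
\item[(i)] a stub at an urgent vertex;
\item[(ii)] a dead stub;
\item[(iii)] a stub at an irregular vertex.
\end{itemize}
Expose its edge. If the edge is nondegenerate and has no dead stub, \emph{accept} it: add it to the matching and declare all remaining stubs at its vertices dead. The procedure ends when no rule applies.

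Call steps of the first two sorts \emph{forced}. Let $S$ be the set of vertices that have so far been irregular at some time. We abort if any of the following occurs:
\begin{itemize}
\item[(A)] $|S|$ exceeds $n/k^{10}$;
\item[(B)] $n$ steps have been taken;
\item[(C)] there have been $L:=n^{0.95}$ consecutive forced steps;
\item[(D)] some uncovered vertex has no remaining stubs.
\end{itemize}
If we never abort, the matching and the unexposed colored edges are as required. So it is enough to show that each of (A)--(D) is unlikely to be the cause of aborting.

Before aborting we expose at most $n=o(m)$ rows. Hence, given the past, each mate is equal to any particular stub with probability $O(1/m)$.

\medskip\noindent
(A) Until it joins $S$, an uncovered vertex loses stubs only as mates. To join $S$ it must therefore either start with some color degree outside $(1\pm\delta/2)\kappa$, or lose $\delta\kappa/2$ of its marked stubs as mates. There are at most $rn$ mates, each a marked stub at this vertex with conditional probability $O(1/n)$. So both events have probability $e^{-\Omega(k)}$, and Markov's inequality disposes of (A).

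\medskip\noindent
(B) Every accepted edge meets $S$, so $O(n/k^{10})$ vertices are covered or in $S$. By \eqref{degs} and Cauchy--Schwarz,
\begin{equation}\label{vol}
\text{these vertices have total volume }O(n/k^4).
\end{equation}
Each selected stub was dead initially or is at one of these vertices. So there are at most $n^{0.9}+O(n/k^4)<n$ steps, and (B) does not occur.

\medskip\noindent
(C) Let $Z$ be the number of remaining dead stubs plus $k^2$ times the number of urgent vertices. A step is forced exactly when $Z>0$, and any step changes $Z$ by at most $n^{o(1)}$. In particular $Z\le n^{0.9}$ at the beginning of each run of forced steps.

A vertex that becomes urgent had at most $\kappa/2+r$ stubs before the step, so was in $S$. By \eqref{vol}, a forced step thus creates $O(k^{-5})$ urgent vertices in expectation.

A step of sort (ii) removes a dead stub and creates none, so $Z$ has drift at most $-1+O(k^{-3})$. In a step of sort (i) the edge is accepted with probability $1-o(1)$, because there are $o(m)$ dead stubs and all degrees are $n^{o(1)}$. The expected number of new dead stubs is at most $\kappa+O(\sum d_v^2/m)=O(k)$. So here the drift is at most $-(1-o(1))k^2+O(k)$.

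Thus $Z$ has drift at most $-1/2$ in every forced step. By Azuma's inequality, a run beginning at a given time lasts $L$ steps with probability at most $\exp[-L^{1-o(1)}]$. A union bound over starting times disposes of (C).

\medskip\noindent
(D) A step removes at most $r$ stubs from an uncovered vertex $v$, so $v$ has at least $\kappa/2-r$ stubs when it becomes urgent. From then until $v$ is covered all steps are forced, so there are at most $L$ of them. During these steps the number of dead stubs is at most $n^{0.9}+Ln^{o(1)}\le n^{0.96}$.

Let $w=\lfloor\kappa/(5r)\rfloor$. For $v$ to lose all its stubs, there must be either $w$ steps in which a mate is at $v$, or $w$ steps in which a stub at $v$ is selected and its edge is not accepted. The probability of this is at most
\[
\big(L\cdot O(d_v/m)\big)^w+\big(d_v\cdot O(n^{0.96}/m)\big)^w=O(n^{-0.03w}).
\]
This is $o(1/n)$ since $w\to\infty$, and a union bound over $v$ finishes the proof of Lemma~\ref{LClean}.\qed

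\section{Fractional matchings}\label{Frac}

The following lemma lets us correct small discrepancies at the vertices by proportionally small changes in edge weights.

\begin{lemma}\label{LFrac}
Let $d$ be $(\kappa,1/2)$-regular, with $1\ll\kappa=n^{o(1)}$. Then w.h.p.\ $\h=\h(d)$ has the following property. For every $b:V\to[-1,1]$ that sums to zero on each $V_a$, there are real weights $y_e$ on the edges such that
\[
|y_e|\le20r/\kappa\quad\text{and}\quad\sum_{e\ni v}y_e=b(v)\ \text{ for all }v.
\]
\end{lemma}

\begin{proof}
Let $m$ be the number of edges. For $f:V\to\mathbb R$ write
\[
f(e)=\sum_{v\in e}f(v)\qquad\text{and}\qquad\|f\|=m^{-1}\sum_vd_v|f(v)|.
\]
Let $v_1,\dots,v_r$ be independent, with $v_i$ the vertex of a uniform stub whose type is that of column $i$. Then $\|f\|=\sum_i\E|f(v_i)|$. Set $\beta=2^{-4r-2}$ and $J=\max\{1/\beta,40r(r+1)\}$. W.h.p.\ the following hold.
\begin{itemize}
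\item[(P1)] Every $S\subseteq V$ with $\vol(S)\le\beta m$ meets at least $\frac34\vol(S)$ edges.
\item[(P2)] Uniformly over $f:V\to[-2e^J,2e^J]$ and $c\in[-2,2]$,
\[
m^{-1}\sum_e|f(e)+c|=\E|f(v_1)+\dots+f(v_r)+c|+o(1).
\]
\end{itemize}

For (P1), let $|S|=u$ and $\vol(S)=x$, and expose the edges meeting $S$ one at a time. Failure requires that at least $x/4$ of the at most $rx$ mates be at $S$, and each is at $S$ with conditional probability at most $2x/m$. So failure has probability at most $p^{x/4}$, where $p=2^{4r+1}x/m$. We have $p\le1/2$, $p=O(u/n)$ and $x\ge\kappa u/2$, so this probability is at most $(O(2^{-\kappa/8}u/n))^u$. There are at most $(ern/u)^u$ sets of size $u$, and a union bound gives (P1).

For (P2), any fixed precision is achieved by a net of $e^{O(n)}$ pairs $(f,c)$. For each pair, a deviation of fixed size has probability $e^{-\Omega(m)}$, and $m\gg n$. (In these two estimates the constants depend on the precision.)

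Assume (P1) and (P2). We claim that if $0$ is a median of every $f(v_i)$, then for all real $c$,
\begin{equation}\label{ell1}
\Lambda:=m^{-1}\sum_e|f(e)+c|\ge\|f\|/(10r).
\end{equation}
This implies the lemma. Any function on $V$ can be written as $f+f'$, with $f$ as in the claim and $f'$ constant on each $V_a$. Then $f'(e)=c$ does not depend on $e$, and
\[
\langle b,f+f'\rangle=\langle b,f\rangle\le\frac{2m}\kappa\|f\|\le\frac{20r}\kappa\sum_e|(f+f')(e)|.
\]
The right side is the support function of the compact convex set of vectors representable as in the lemma. So $b$ belongs to this set.

To prove \eqref{ell1} we may assume $\|f\|=1$. We may also assume $|c|\le2$, as otherwise $\Lambda\ge|c|-\|f\|\ge1$. Let $S_t=\{v:|f(v)|>t\}$. Since $\int_0^\infty\vol(S_t)\,dt=m$, some $t\in[2,2e^J]$ has $t\vol(S_t)\le m/J$. Write $f=f_1+f_2$, where $f_1$ is the truncation of $f$ to $[-t,t]$. Then $\|f_1\|+\|f_2\|=1$, and $f_2$ is supported on $S_t$, which has volume at most $\beta m$.

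Suppose first that $\|f_2\|\ge1/(4r)$. For each edge,
\[
|f_2(e)|\ge2\max_{v\in e}|f_2(v)|-\sum_{v\in e}|f_2(v)|.
\]
Summing over $e$ and applying (P1) to the level sets of $|f_2|$ gives $\sum_e|f_2(e)|\ge m\|f_2\|/2$. Only the at most $\vol(S_t)$ edges meeting $S_t$ contribute to this sum. Restricting $\Lambda$ to those edges, we get
\[
\Lambda\ge\frac{\|f_2\|}2-\frac{(rt+2)\vol(S_t)}m\ge\frac1{8r}-\frac{r+1}J\ge\frac1{10r}.
\]

Now suppose $\|f_2\|<1/(4r)$. Since $0$ is a median of $f_1(v_i)$, we have $\E|f_1(v_i)+z|\ge\E|f_1(v_i)|$ for every real $z$. So by independence and (P2),
\[
\Lambda\ge\max_i\E|f_1(v_i)|-\|f_2\|-o(1)\ge\frac{\|f_1\|}r-\|f_2\|-o(1)\ge\frac1{10r}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{LTwo}}\label{Second}

The expected number of degenerate edges in $\h_1$ is $O(\kappa)$. So we may fix an $\h_1$ that has at most $n^{0.1}$ of them and satisfies Lemma~\ref{LFrac}. Let $d^1$ be its degree sequence and $m_1$ its number of edges. Let $\h=\h(d)$ have $m$ edges.

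\subsection{A balancing matching}
Set $\theta=1/(20r)$ and $\alpha=(1-\theta)/\kappa$. We want a random matching of $\h_1$ that leaves each $v$ uncovered with probability $\alpha d_v$.

Let $x_0=(n-\alpha m)/m_1=(\theta+O(\delta))/\kappa$. The function $1-\alpha d_v-x_0d^1_v$ is $O(\delta)$ in absolute value and sums to zero on each $V_a$. So for small enough $\delta$, Lemma~\ref{LFrac} gives weights $x_e\in[0,2\theta/\kappa]$ on $\h_1$ with $\sum_{e\ni v}x_e=1-\alpha d_v$ for all $v$. Reset the weights of degenerate edges to zero.

Write $e'\sim e$ if $e'$ and $e$ are distinct edges of $\h_1$ with a common vertex. Each $e$ has at most $2r\kappa$ such neighbors, so the map
\[
z\mapsto\Big(x_e\prod_{e'\sim e}(1-z_{e'})^{-1}\Big)_e
\]
sends $[0,4\theta/\kappa]^{\h_1}$ into itself. By Brouwer's theorem it has a fixed point $z$.

Choose each $e\in\h_1$ independently with probability $z_e$. Let $\A$ be the matching consisting of the chosen edges with no chosen neighbor. Then $\pr(e\in\A)=x_e$. Writing $p_v$ for the probability that $\A$ does not cover $v$, we have:
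\begin{itemize}
\item[(M1)] $p_v=\alpha d_v$ for all but at most $rn^{0.1}$ vertices;
\item[(M2)] $\sum z_e=O(n)$, and changing one choice adds or removes at most $r$ edges of $\A$;
\item[(M3)] $\E|\A|\le n/8$, so $\pr(|\A|\le n/4)\ge1/2$.
\end{itemize}

Given $\A$, choose one stub of $\h$ at each uncovered vertex, uniformly and independently. These form a set $B$ with $r_ab$ stubs of type $a$, where $b=n-|\A|$. Say $B$ is \emph{closed} if it is a union of edges of $\h$. In that case those edges complete $\A$ to a p.m. For a fixed $B$, the probability of being closed is
\[
\pi(b)=\binom mb\Big/\prod_a\binom{r_am}{r_ab}.
\]
Define a function of $\h$ by averaging over $(\A,B)$:
\[
X=\E_{\A,B}\big[\mathbf 1\{|\A|\le n/4,\ B\text{ closed}\}/\pi(b)\big].
\]
Then $\E X\ge1/2$, and $X>0$ implies that $\h_1\cup\h$ has a p.m. By Cauchy--Schwarz, the lemma will follow from
\begin{equation}\label{goal}
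\E X^2=O(1).
\end{equation}

\subsection{The second moment}
Let $(\A',B')$ be an independent copy of $(\A,B)$, with $b'=n-|\A'|$. For now fix $\A$ and $\A'$, each of size at most $n/4$. Let $J_a$ be the number of stubs of type $a$ in $B\cap B'$. The $J_a$'s are independent sums of independent Bernoulli variables. Their means are
\[
\mu_a=\sum\{1/d_v:\ v\in V_a\text{ is covered by neither $\A$ nor $\A'$}\}.
\]
Set $\mu=bb'/m$ and $\lambda_a=\log(\mu_a/(r_a\mu))$. Both $\mu$ and $\mu_a$ are $\Theta(n/\kappa)$, so $\lambda_a=O(1)$.

The sets $B$ and $B'$ can both be closed only if $J_a=r_aj$ for all $a$, for some integer $j\in[0,n]$. In that case, direct counting gives
\[
R(j):=\frac{\pr(B\text{ and }B'\text{ are closed})}{\pi(b)\pi(b')}=\frac{H_1(j)}{\prod_aH_{r_a}(j)}.
\]
Here $H_u(j)$ is the probability that independent uniform subsets of $[um]$, of sizes $ub$ and $ub'$, have exactly $uj$ common elements.

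Let $\psi(j)=\mu\varphi(j/\mu)$ and
\[
I(j)=\sum_{i=1}^4\bar c_i\,\varphi(c_i/\bar c_i),
\]
where $(c_i)=(j,\,b-j,\,b'-j,\,m-b-b'+j)$ and $(\bar c_i)$ is the same list with $\mu$ in place of $j$. Call $j$ \emph{central} if $\mu/2\le j\le2\mu$. By Stirling's formula, $H_u(j)e^{uI(j)}$ is $\Theta(\mu^{-1/2})$ for central $j$, and is between $n^{-O(1)}$ and $n^{O(1)}$ for all feasible $j$.

The first term of $I(j)$ is $\psi(j)$. The others are $O((j-\mu)^2/n)$, since $\varphi(x)\le(x-1)^2$. The function $(x-1)^2/\varphi(x)$ is increasing and $j/\mu\le n/\mu=\Theta(\kappa)$, so
\[
(j-\mu)^2/n=O(\psi(j)/\log\kappa).
\]
Thus $I(j)=(1+o(1))\psi(j)$ uniformly in $j$, and
\begin{equation}\label{Rbd}
R(j)\le e^{(r-1+o(1))\psi(j)}\cdot
\begin{cases}O(\mu^{(g-1)/2})&\text{if $j$ is central,}\\ n^{O(1)}&\text{otherwise.}\end{cases}
\end{equation}

To bound $\pr(J_a=r_aj)$ we use Lemma~\ref{LPoint}. The exponent there is
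\begin{align*}
\mu_a\varphi(r_aj/\mu_a)&=r_a\big[\psi(j)-j\lambda_a+\mu(e^{\lambda_a}-1)\big]\\
&\ge r_a\big[\psi(j)-(j-\mu)\lambda_a\big]\\
&\ge r_a\big(1-\tfrac1{4r}\big)\psi(j)-O(\mu\lambda_a^2).
\end{align*}
The last line is the inequality $\psi(j)\ge t(j-\mu)-\mu(e^t-1-t)$ with $t=4r\lambda_a$. Combining this with \eqref{Rbd}, and writing $\Sigma=\mu\sum_a\lambda_a^2$, we obtain
\[
R(j)\prod_a\pr(J_a=r_aj)\le e^{-\psi(j)/2+O(\Sigma)}\cdot
\begin{cases}O(\mu^{-1/2})&\text{if $j$ is central,}\\ n^{O(1)}&\text{otherwise.}\end{cases}
\]
For central $j$ we have $\psi(j)\ge(j-\mu)^2/(4\mu)$, and for other $j$ we have $\psi(j)\ge\mu/16=n^{1-o(1)}$. So the sum of these bounds over $j$ is $O(e^{O(\Sigma)})$.

Now let $\A$ and $\A'$ vary, with no restriction on their sizes, and set $D_a=\mu_a-r_a\mu$. When both matchings have size at most $n/4$, we have $\Sigma=O(\kappa\sum_aD_a^2/n)$. Hence, by H\"older's inequality,
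\begin{equation}\label{last}
\E X^2=O\big(\max_a\E\exp[O(\kappa D_a^2/n)]\big).
\end{equation}

It is here that the choice of $\A$ matters. With sums over $v\in V_a$, we have $r_a\E b=\sum p_v$ and $r_am=\sum d_v$. So by (M1),
\[
0\le\E D_a=\sum\frac{p_v^2}{d_v}-\frac{(\sum p_v)^2}{\sum d_v}\le\sum\frac{(p_v-\alpha d_v)^2}{d_v}=O(n^{0.1}),
\]
and in particular $\kappa(\E D_a)^2/n=o(1)$.

By (M2), changing one of the choices defining $\A$ or $\A'$ changes $D_a$ by $O(1/\kappa)$. Also $|D_a|=O(n/\kappa)$ always. So \eqref{Free} gives, for all $t\ge0$,
\[
\pr(|D_a-\E D_a|\ge t)\le2\exp[-\Omega(\kappa^2t^2/n)].
\]
Since $\kappa\to\infty$, the expectations in \eqref{last} are $1+o(1)$. This proves \eqref{goal} and Lemma~\ref{LTwo}, and completes the proofs of all the theorems of Section~\ref{Intro}.\qed

\end{document}
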